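# Localization at all energies for a continuous Anderson model in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the alloy-type Schrödinger operator on $L^2(\mathbb R^2)$ with one nonnegative random coupling per unit cell. When the couplings have a regular density with a polynomial tail, we prove exponential and strong dynamical localization at every positive energy, for every strength of the disorder. The main construction shows that finitely many couplings can imitate a rank-one scatterer of uniformly distributed phase, to any polynomial accuracy. We show that a sparse family of such scatterers screens all waves. We then prove that the conductivity tends to zero as the family becomes sparser, and apply a multiscale analysis.

## 1. Introduction: models and results

We are concerned with the continuous Anderson model
$$H(\omega)=-\Delta+\sum_{n\in\mathbb Z^2}\omega_n\mathbf 1_n\quad\text{on }L^2(\mathbb R^2),\tag{1}$$
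where $\mathbf 1_n$ is the characteristic function of the *cell* $n+[0,1)^2$. The $\omega_n$ are i.i.d. with density $\rho$. We assume that $\rho$ is Lipschitz on $\mathbb R$, zero on $(-\infty,0]$ and positive on $(0,\infty)$, and that for almost every $v>0$,
$$\rho'(v)\ge-\frac{C\rho(v)}{1+v},\qquad|\rho'(v)|\le C(1+v)^{-7}.\tag{2}$$
Examples are $\rho(v)=c\,v(1+v)^{-a}$ with $a\ge7$, so any finite number of moments may exist. If the law of $\omega_0$ satisfies these assumptions, so does that of $\lambda\omega_0$ for every $\lambda>0$. The disorder can therefore be arbitrarily weak and, by scaling, the cells can have any size. The almost sure spectrum is $\Sigma=[0,\infty)$.

**Definition 1** ([K08]). Let $I$ be an open interval and $E_\omega$ the spectral projection of $H(\omega)$. We say that $H(\omega)$ has, in $I$:

- (EL) if almost surely its spectrum in $I$ is pure point, with exponentially decaying eigenfunctions;
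- (SDL) if $\mathbb E\sup_t\|\langle x\rangle^ne^{-itH(\omega)}E_\omega(I')\psi\|^2<\infty$ for all $n$, all compact $I'\subset I$ and all compactly supported $\psi$;
- (SSEHSKD) if $\mathbb E\sup_{|f|\le1}\|\mathbf 1_xf(H(\omega))E_\omega(I')\mathbf 1_y\|_{HS}^2\le C_{I',\zeta}e^{-|x-y|^\zeta}$ for all compact $I'\subset I$ and all $\zeta<1$.

**Theorem 1.** *Under these assumptions, $H(\omega)$ has (EL), (SDL) and (SSEHSKD) in $(0,\infty)$. In particular, its spectrum is almost surely pure point.*

Let $\Lambda_L$ be the centered square of side $L$, and $R_L(E)$ the resolvent of the Dirichlet restriction of $H(\omega)$ to $\Lambda_L$. Theorem 1 follows from an initial length scale estimate valid at every energy.

**Theorem 2.** *For every $E>0$ there is a sequence $L\to\infty$ in $6\mathbb N$ along which*
$$\mathsf P\big(\|\mathbf 1_{\Lambda_L\setminus\Lambda_{L-3}}R_L(E)\mathbf 1_{\Lambda_{L/3}}\|\le L^{-5}\big)\to1 .$$

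The proof follows this plan.

1. We find, inside the law of the potential, rare configurations which act on the rest of the plane like a rank-one perturbation with a Cauchy coefficient. We call them resonators.
2. We replace the resonators by absorbers, and prove that these screen all waves at a polynomial distance.
3. We prove that the conductivity of the network of absorbers tends to zero as it becomes sparser.
4. We deduce Theorem 2 and apply a multiscale analysis.

Localization at all energies in dimension two was predicted in [AALR79]. For continuous models, localization is known on the line [DSS02], and for matrix-valued models on the line under conditions on the Fürstenberg group [B09]. The latter paper puts forward large energies in the plane as its motivating problem. For alloy-type operators on $\mathbb R^2$ at weak disorder, the published results we know concern spectral edges [CH94, BK05, GK13].

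The closest earlier work is the preprint [O26], which proves pure point spectrum on $\mathbb Z^2$ for the uniform law, without exponential or dynamical localization. The following ideas appear there: absorbing ports, the Dirichlet energy built from $|S_{ab}|^2$, its decrease when a port is closed with a Cauchy variable, and a hierarchy of rare resonant cells with a screening estimate. The special role of the Cauchy law goes back to [L69], and its Brownian interpolation is used in [S26]. We use no theorem from these papers.

The decrease of the energy rests on a single site being a rank-one perturbation. In (1) each coupling has infinite rank, while a bounded region contains only finitely many couplings. Sections 3 and 4 overcome this. Our argument for the vanishing of the conductivity also differs from the one outlined in [O26].

We do not settle the whole conjecture. The resonators use the polynomial tail of $\rho$, so bounded laws, and the Bernoulli law in particular, are not covered. We obtain no bound on the localization length.

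Section 2 introduces scattering matrices and a priori bounds. Section 3 constructs the resonators, and Section 4 proves screening. Section 5 treats the conductivity. Section 6 proves Theorems 2 and 1.

## 2. Scattering matrices

### 2.1. Ports

Fix $E>0$. We work on tori $\mathbb T_N=\mathbb R^2/N\mathbb Z^2$, tiled by square *blocks* of side $\ell$. Each block contains a translate of a fixed rectangle of cells, its *site*, at distance at least $20$ from its boundary. The other cells are *free*. The site, $\ell$, and an integer $J$ are chosen in Section 3. **Multiplicative constants may depend on these choices, but exponents do not.**

We write $B_j(Q)$ for the union of the blocks within $j$ steps of a block $Q$. We write $\chi_U$ for the characteristic function of the free cells of $U$, and $\|u\|_U=\|\chi_Uu\|$. Cutoff functions are constant near each site.

An operator $A=-\Delta+V+\mathcal K-E$ is *admissible* if:

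- $V$ is constant on cells, with $\operatorname{Re}V\ge-2$ and $\operatorname{Im}V\le0$;
- $\mathcal K$ is a sum of operators acting in single sites, each real symmetric of rank at most $J$, plus possibly a term $-if\otimes f$ with $f$ real;
- no nonzero null vector of $A$ is supported in a site.

By unique continuation, $A$ is invertible as soon as $\operatorname{Im}V<0$ on some free cell. A cell is *absorbing* if $V=-i$ there. To *erase* a union of blocks means to make all its cells absorbing and to set $\mathcal K=0$ in it.

A random admissible operator is *regular* if each non-absorbing free cell carries $\omega_n-i\gamma_n$, where $0\le\gamma_n\le2$ and these $\omega_n$ are independent of each other and of all the remaining data. It is then almost surely invertible, by the analytic Fredholm theorem. We put $G=A^{-1}$.

Write $-\operatorname{Im}A=YY^{\mathsf T}=\sum_aY_aY_a^{\mathsf T}$, where $a$ runs over the *ports*. A cell with $\operatorname{Im}V<0$ is a port, with space $L^2(\text{cell})$ and $Y_a=|\operatorname{Im}V|^{1/2}$. A term $-if\otimes f$ is a one-dimensional port, with $Y_a=f$. The *flux* of $\psi$ into $a$ is $\|Y_a^{\mathsf T}\psi\|^2$. Since $\operatorname{Im}G=G^*YY^{\mathsf T}G$, the operator $S=1+2iY^{\mathsf T}GY$ is symmetric and unitary, and
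$$\|Y^{\mathsf T}G\chi_U\|^2\le\|\chi_UG\chi_U\|.\tag{3}$$

To *close* a set $X$ of ports of $A'$ means to replace $-iY_xY_x^{\mathsf T}$ by $w_xY_xY_x^{\mathsf T}$ for $x\in X$, with $w_x$ real. Put $\zeta_x=(w_x+i)/(w_x-i)$. The resolvent identity gives the new resolvent and the new scattering matrix on the other ports $Z$:
$$G'+2iG'Y_XK(\zeta)Y_X^{\mathsf T}G',\qquad S_{ZZ}+S_{ZX}K(\zeta)S_{XZ},\qquad K(\zeta)=\zeta(1-S_{XX}\zeta)^{-1}.\tag{4}$$
These formulas extend to $\operatorname{Im}w_x<0$, that is, $|\zeta_x|<1$. A standard Cauchy variable $w_x$ corresponds to a uniform phase $\zeta_x$.

### 2.2. Averages

**Lemma 1.** *Let the $\zeta_x$ be independent uniform phases, or one common uniform phase.*

*(i) For $\frac14\le s<1$, $\ \mathbb E\|TK(\zeta)T'\|_{HS}^s\le\frac C{1-s}\|T\|_{HS}^s\|T'\|_{HS}^s$.*

*(ii) $\mathbb E\,K(\zeta)=0$ weakly, and $\mathbb E\|S_{ZX}K(\zeta)v\|^2\le\|v\|^2$.*

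*(iii) Let $r(\zeta)=r(0)+\langle u,K(\zeta)v\rangle$ and $\mathfrak m=|r(0)|+\|u\|\|v\|$. Fix a point $z$ of the open polydisc, a product of arcs $\mathcal J$, and $s>0$. There is $C$, depending only on $z,\mathcal J,s$, such that for all $0<\kappa<1$,*
$$|r(z)|\le\kappa\,\mathfrak m+C\kappa^{-C}\Big(\int_{\mathcal J}|r|^s\Big)^{1/s}.$$

*Proof.* Replace $\zeta$ by $e^{i\theta}\zeta$ and average over $\theta$ first. The form $\langle v,(1-S_{XX}\zeta)^{-1}v\rangle$ has nonnegative real part, so Kolmogorov's inequality and polarization give (i) for rank-one $T,T'$. The general case follows by testing against independent Gaussian vectors; compare [AENSS06, Lemma 3.1].

For (ii), expand in powers of $e^{i\theta}$. Parseval's sum telescopes, because $S_{ZX}^*S_{ZX}=1-S_{XX}^*S_{XX}$.

For (iii), bound $\log|r(z)|$ by the Poisson integral of $\log|r|$. Apply Jensen's inequality on $\mathcal J$, and on its complement together with (i). This gives $|r(z)|\le C\mathfrak m^{1-c}(\int_{\mathcal J}|r|^s)^{c/s}$. Conclude by Young's inequality. ∎

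By (2), $\rho(v+u)\ge e^{-Cu}\rho(v)$ for $u\ge0$. Let $\Gamma=\sum\Gamma_n\mathbf 1_n$ be supported on non-absorbing free cells, with $0\le\Gamma_n\le2$ and $\sum\Gamma_n\le C$. Then for every $F\ge0$,
$$c\,\mathbb E\int_0^1F(\omega+\tau\Gamma)\,d\tau\le\mathbb EF(\omega)\le C\,\mathbb E\int_{-1}^0F(\omega+\tau\Gamma)\,d\tau.\tag{5}$$
The operators $A+\tau\Gamma$ are obtained from $A-i\Gamma$ by (4), with one common phase.

### 2.3. A priori bounds

**Lemma 2.** *Let $A,A'$ be admissible and equal outside a union of blocks $U$. Suppose that $|V|,|V'|\le m$ and $-\operatorname{Im}V'\ge\nu$ on the free cells of $U$, where $\nu\le1\le m$. If $f$ vanishes on $U$, then $\|G'f\|_U\le Cm\nu^{-1}\|Gf\|_U$.*

*Proof.* Let $\psi=Gf$. Take a cutoff $\vartheta$ vanishing near the sites of $U$ and equal to $1$ outside $U$. Then $G'f=\vartheta\psi-G'h$, with $h=(V'-V)\vartheta\psi+[-\Delta,\vartheta]\psi$ supported on the free cells of $U$. Caccioppoli's inequality gives $\|h\|\le Cm\|\psi\|_U$. Finally $\|\chi_UG'\chi_U\|\le\nu^{-1}$. ∎

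Let $\alpha_U$ be the norm $\|Gf\|_U$ after erasing $U$, and let $|U|$ be the number of blocks in $U$. Lemma 2 has two consequences for regular operators, conditionally on the outside of $U$:
$$\alpha_U\le C|U|\,\|Gf\|_U\ \text{ with probability}\ \ge\tfrac12,\qquad\mathbb E\|Gf\|_U^4\le C|U|\nu^{-4}\alpha_U^4.\tag{6}$$
The second holds when $-\operatorname{Im}V\ge\nu$ on the free cells of $U$.

**Lemma 3.** *Let $A'=A-i\Gamma$ have $-\operatorname{Im}V'\ge\nu$ on the free cells of $B_1(Q)$. Put $\psi'=G'f$ and $\psi_\tau=(A+\tau\Gamma)^{-1}f$. For $\frac14\le s<1$,*
$$\int_{-1}^1\|\psi_\tau\|_Q^s\,d\tau\le\frac C{1-s}\big(\|\psi'\|_Q+\nu^{-1/2}\|\Gamma^{1/2}\psi'\|\big)^s.\tag{7}$$
*For a regular operator, any blocks $Q,Q'$ and any distinct ports $a,a'$,*
$$\mathbb E\|\chi_QG\chi_{Q'}\|_{HS}^{3/4}\le C,\qquad\mathbb E\|S_{aa'}\|_{HS}^3\le C.\tag{8}$$
*The first bound in (8) also holds conditionally on the outside of $B_1(Q)\cup B_1(Q')$.*

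*Proof.* Let $T=\chi_QG'|\operatorname{Im}V'|^{1/2}$. We claim that its singular values satisfy $s_j(T)\le C\nu^{-1/2}/j$.

For $u=G'|\operatorname{Im}V'|^{1/2}\phi$ we have $\|u\|_{B_1(Q)}\le\nu^{-1/2}\|\phi\|$. Let $A_0$ be the Dirichlet operator $-\Delta+V'-E$ on $B_1(Q)$, plus a multiple of a fixed finite-rank spectral projection of $-\Delta$, chosen so that $\operatorname{Re}A_0\ge c(1-\Delta)$. Then $s_j(A_0^{-1})\le C/j$. Take a cutoff $\vartheta$ equal to $1$ on $Q$ and supported well inside $B_1(Q)$. Then $\vartheta u$ is $A_0^{-1}$ applied to a vector of norm at most $C\nu^{-1/2}\|\phi\|$, plus a term of bounded rank in $\phi$. This proves the claim.

Now (4) and Lemma 1(i) give (7). With (5) they also give the first bound in (8).

For the second, only two cell ports need an argument. Let $\Gamma$ be the indicator of the non-absorbing free cells in the neighborhoods $B_1$ of their blocks, and let $\lambda=\|\Gamma G\Gamma\|$. Use
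$$G=G'-iG'\Gamma G'-G'\Gamma G\Gamma G'.$$
It shows that $S_{aa'}$ is an operator of bounded Hilbert–Schmidt norm plus one with singular values at most $C(1+\lambda)/j^2$. Since $\|S_{aa'}\|\le1$, we get $\|S_{aa'}\|_{HS}^2\le C(1+\lambda)^{1/2}$. ∎

## 3. Resonators

### 3.1. Statement

For a large integer $R$, let $I=(0,R)^2$ and take as site $P=(-1,R+1)\times(-2,R+1)$. The *mouth* is the cell $(-1,0)^2$, which touches $I$ only at the origin. The other cells of $P\setminus I$ are the *walls*. Let $Q$ be the block containing $P$, let $\chi=\chi_Q$, and let $\Omega_{\rm out}$ be the interior of the union of the free cells and the mouth. Denote by $\mathcal G_\infty$ the Dirichlet resolvent $(-\Delta+1)^{-1}$ on $\Omega_{\rm out}$.

Given a content of the site, its *local resolvent* is the inverse of the corresponding Dirichlet operator on $Q$, with potential $v_0=E+1$ on the free cells.

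**Proposition 1.** *There is $C_0=C_0(E,\rho)$ such that, for every $q$, one can choose $R,\ell,J$ with the following property. For all large $M$ there is a joint law of a configuration $\omega_P$ on the site, of data $(V_*,X,f)$, and of a standard Cauchy variable $\mathsf c$ independent of these data. Here $V_*\ge v_0$, $X$ is real symmetric, $f$ is real, and $\|X\|+\|f\|^2\le\frac12$.*

*The contents $V_*+X+z\,f\otimes f$, with $z$ real or $z=-i$, are admissible. Their local resolvents $\mathcal G^z$, and the local resolvent $\mathcal G^\omega$ of $\omega_P$, satisfy:*

*(a) The law of $\omega_P$ is at most $M^{C_0}$ times the product law, and $\max\omega_P\ge M$.*

*(b) $\|\chi(\mathcal G^\omega-\mathcal G^{\mathsf c})\chi\|\le M^{-q}$ outside an event of probability $M^{-q}$.*

*(c) $\gamma:=\|\chi\mathcal G^{-i}f\|\ge M^{-C_0}$. Along any sequence of data with $M\to\infty$, $\mathcal G^{-i}\chi\to\mathcal G_\infty\chi$ in norm, and every subsequence of $\gamma^{-1}\chi\mathcal G^{-i}f$ has a limit point in $L^2$ which is a nonzero multiple of $\chi\,\partial_1\partial_2\mathcal G_\infty(0,\cdot)$.*

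Fix $\ell_0$ with $2\pi^2\ell_0^{-2}<E/2$, and let $\mathcal C=(3,3+\ell_0)^2$ be the *cavity*. The *control cells* are the cells of $I$ in $\{x_1>\ell_0+6\}$. Put $V_*=v_0$ on the free cells, the control cells and one cell of $\mathcal C$. Choose its other values independently and uniformly:

- in $[M,2M]$ on the two wall cells touching the origin;
- in $[\log^3M,2\log^3M]$ on the other walls;
- in $[\log M,2\log M]$ on the ring of cells around $\mathcal C$;
- in $[v_0,v_0+1/\log M]$ on the mouth and the remaining cells of $I$.

Let $\mathcal G$ be the local resolvent of $V_*$. It preserves positivity and has norm at most $1$. Let $\Omega_{\rm in}$ be $I$ with the cavity and its ring removed, and let $D$ be the union of the cavity and the control cells.

### 3.2. Two lemmas

The first lemma says that the opening at the origin lets through only finitely many modes with polynomial amplitude.

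**Lemma 4.** *For every $q'$ there is $\mathsf n$ with the following property. Let $\psi=\mathcal Gg$, with $\|g\|\le M^{q'}$. Suppose that $g$ is supported on the free cells and $\|\psi\|_{L^2(D)}=1$. As $M\to\infty$, a subsequence converges on $I$, in $L^2$ away from $0$. The limit belongs to the space $\mathcal F$ of solutions of $(1-\Delta)\psi=0$ in $\Omega_{\rm in}$ which vanish on $\partial\Omega_{\rm in}\setminus\{0\}$ and are $O(|x|^{-\mathsf n})$. The same holds in $\Omega_{\rm out}$ when $D$ and the free cells are exchanged.*

*Proof.* Let $a(r)^2=r^{-2}\int|\psi|^2$, integrated over the half of the annulus $r<|x|<2r$ lying on the relevant side of the line $x_1+x_2=0$. Away from the source, $|\psi|$ is subharmonic, and it decays exponentially into the walls. On a curve running through the walls and separating the two sides, it is therefore $O(M^{-\infty})$ at distance at least $M^{-1/4}/2$ from $0$. By the maximum principle, for $r\ge M^{-1/4}/2$,
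$$|\psi|\le Ca(r)+O(M^{-\infty})$$
on the relevant side, outside the disc of radius $3r/2$. In particular $a(r)\ge c$.

Fix an odd $\mathsf n>4q'+8$. We claim that there is $r_0>0$ such that, for large $M$ and $M^{-1/4}\le r\le r_0$,
$$a(r)\ge2^{\mathsf n}a(2r)\ \Longrightarrow\ a(r/2)\ge2^{\mathsf n}a(r).$$
Otherwise, rescale a sequence of counterexamples with $r\to0$. Since $r^2M\to\infty$, the limit is harmonic in a quadrant outside a disc, vanishes on the sides, and is bounded at infinity. It satisfies $a(1)=1$, $a(2)\le2^{-\mathsf n}$ and $a(\frac12)\le2^{\mathsf n}$. But for this limit $a(r)^2=\sum_{j\ge1}c_jr^{-4j}$ with $c_j\ge0$. Equality in the Cauchy–Schwarz inequality then forces a single term, with $2j=\mathsf n$. This is impossible.

Since $a(M^{-1/4})\le M^{q'+1}$, the claim implies $a(r)\le2^{\mathsf n}a(2r)$ for each fixed $r\le r_0$ and large $M$. So $\psi/a(r_0)$ is precompact away from $0$, and its limits are nonzero elements of $\mathcal F$. By unique continuation they do not vanish on $D$, so $a(r_0)$ stays bounded. ∎

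By odd reflection, an element of $\mathcal F$ is determined by its singular terms $K_{2j}(r)\sin2j\theta$ with $2j\le\mathsf n$. Thus $\dim\mathcal F\le\mathsf n/2$.

The second lemma is in the spirit of Calderón's problem.

**Lemma 5.** *Given $\mathsf n$, the following holds for large $R$. Let $\phi_1,\phi_2,\dots$ be a basis of $\mathcal F$. Let $\phi_0>0$ solve $(1-\Delta)\phi_0=0$ in $\Omega_{\rm in}$, be bounded near $\partial I$ and vanish there. Then the vectors $(\int\mathbf 1_n\phi_i\phi_j)_n$, $i\le j$, indexed by the control cells, are linearly independent.*

*Proof.* Otherwise let $R\to\infty$. Use the basis with prescribed singular terms, and normalize $\phi_0$ at a fixed point. By Harnack's inequality and the maximum principle, we obtain exponentially decaying solutions in the quadrant with the cavity and its ring removed. They are linearly independent because of their behavior at $0$. We also obtain a nonzero symmetric matrix $(c_{ij})$ such that $\sum c_{ij}\phi_i\phi_j$ has integral zero on every cell in $\{x_1>\ell_0+6\}$.

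Extend the $\phi_i$ oddly in $x_2$. For $x_1>x_0=\ell_0+5$,
$$\phi_i(x)=\int\hat\phi_i(\xi)e^{i\xi x_2-(x_1-x_0)\mu(\xi)}d\xi,\qquad\mu(\xi)=\sqrt{1+\xi^2},$$
with $\hat\phi_i$ real-analytic and linearly independent. Put $\hat c(\xi,\xi')=\sum c_{ij}\hat\phi_i(\xi)\hat\phi_j(\xi')$.

The cell integrals are the moments of the image of a measure $b\,\hat c\,d\xi\,d\xi'$ under
$$(\xi,\xi')\mapsto\big(e^{i(\xi+\xi')},e^{-\mu(\xi)-\mu(\xi')}\big).$$
Here $b$ is symmetric, and nonzero near $(0,0)$. The image measure therefore vanishes. Only points near $(0,0)$ are mapped near $(1,e^{-2})$. By strict convexity of $\mu$, the map is injective there up to the exchange of $\xi$ and $\xi'$. So $\hat c$ vanishes near $(0,0)$, hence everywhere. This is a contradiction. ∎

### 3.3. Proof of Proposition 1

**Step 1: the channels.** Let $\mathcal P=\mathbf 1_D\mathcal G\chi$, with singular value decomposition $\mathcal Pu_i=s_iF_i$. A Harnack chain through the origin, made of $O(\log M)$ discs of radius at least $cM^{-1/2}$, gives $s_1\ge M^{-C}$. We may assume $q>C$.

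Retain the indices with $s_i\ge M^{-3q}$. Let $F$ be the isometry with columns $F_i$, and put $\psi_i=s_i^{-1}\mathcal Gu_i$. By Lemma 4, along subsequences, the $\psi_i$ converge to an orthonormal family in $\mathcal F$. So at most $J=\mathsf n$ indices are retained. Fix $R$ by Lemma 5, and then $\ell$.

For a perturbation $W$ acting in $D$, write the perturbed resolvent as $\mathcal G-\mathcal GT\mathcal G$. Call $\mathcal R=F^{\mathsf T}TF$ the *response* of $W$. If two perturbations have the same response, then
$$\|\chi\mathcal G(T-\tilde T)\mathcal G\chi\|\le2M^{-3q}\|T-\tilde T\|.\tag{9}$$

**Step 2: control of the response.** The true potential will be $V_*+W$, with $W=\xi-v\mathbf 1_{\mathcal C}$ and $\xi$ a small potential on the control cells.

Let $1/p$ be the top eigenvalue of $\mathbf 1_{\mathcal C}\mathcal G\mathbf 1_{\mathcal C}$, with normalized eigenvector $e>0$. As $M\to\infty$, this eigenvalue remains isolated and $p\to1+2\pi^2\ell_0^{-2}$. Thus for $(\xi,v)$ near $(0,p)$, the true potentials on $D$ lie in a compact subset of $(0,\infty)$.

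Let $\varphi=\mathcal Ge$, and let $\varepsilon$ be its value at a fixed point of $\Omega_{\rm in}$. Then $\varepsilon\to0$, and $\varepsilon\ge e^{-C\sqrt{\log M}}$ by Harnack's inequality. Along subsequences, $\varphi/\varepsilon$ converges to a function $\phi_0$ as in Lemma 5.

Put $W'=W+v\,e\otimes e$. The resolvent $\mathcal G'$ of $V_*+W'$ is uniformly bounded for $(\xi,v)$ in a fixed complex neighborhood of $(0,p)$. Set $\psi_i'=s_i^{-1}\mathcal G'u_i$ and $\varphi'=\mathcal G'e$. Since $W'\varphi=\xi\varphi$, the rank-one formula gives
$$\mathcal R=\mathcal R'-\varepsilon^2\beta\beta^{\mathsf T}/d,$$
where
$$\mathcal R'_{ij}=\langle\psi_i,W'\psi_j'\rangle,\qquad\varepsilon\beta_i=\langle e,\psi_i\rangle-\langle\xi\varphi,\psi_i'\rangle,\qquad d=\frac1v-\frac1p+\langle\xi\varphi,\varphi'\rangle.$$
Green's formula on a contour around the ring gives $\langle e,\psi_i\rangle=O(\varepsilon)$. Hence $(\mathcal R',\beta,d)$ is analytic in $(\xi,v)$ and uniformly bounded.

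At $(0,p)$ we have $\mathcal R'=o(1)$ and $d=0$. Up to $o(1)$, the only nonzero derivatives there are
$$\partial_{\xi_n}\mathcal R'_{ij}=\int\mathbf 1_n\psi_i\psi_j,\qquad\partial_{\xi_n}\beta_i=-\int\mathbf 1_n\psi_i\phi_0,\qquad\partial_vd=-p^{-2}.$$
By Lemma 5 the differential is onto, uniformly in $M$ and $V_*$. So the image of Lebesgue measure under $(\xi,v)\mapsto(\mathcal R',\beta,d)$ has density bounded below on a ball of fixed radius.

**Step 3: the coupling.** Choose $(\mathcal R_0,\beta)$ uniformly in a small ball of fixed radius, well inside the section $d=0$ of this ball. We take it so that $\|\mathcal R_0\|$ is small and $|\beta_1|\ge c$. With $g=F^{\mathsf T}\mathcal GF$, define
$$X=F\mathcal R_0(1-g\mathcal R_0)^{-1}F^{\mathsf T},\qquad f=\varepsilon F(1-\mathcal R_0g)^{-1}\beta.$$
The perturbation $X+\mathsf c\,f\otimes f$ has $\tilde T=F(\mathcal R_0+\tau\varepsilon^2\beta\beta^{\mathsf T})F^{\mathsf T}$, where $\tau=\mathsf c/(1+\eta\mathsf c)$ and $\eta=O(\varepsilon^2)$. The density of $\tau$ is at most $C/(1+\tau^2)$.

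Fix a small $\delta>0$.

- If $|\tau|\ge1/\delta$, put $d=-1/\tau$ and $\mathcal R'=\mathcal R_0$.
- Otherwise, choose $d$ uniformly in $[\delta/2,\delta]$ and put $\mathcal R'=\mathcal R_0+\varepsilon^2(\tau+1/d)\beta\beta^{\mathsf T}$.

For large $M$, the point $(\mathcal R',\beta,d)$ lies in the ball of Step 2 and has bounded density. Sample $(\xi,v)$ from Lebesgue measure conditioned on this point. Then $(\xi,v)$ has bounded density, and the two perturbations have exactly the same response.

By (2), $\rho(v)\ge cv^{-C}$ for $v\ge1$. Only two cells have potentials larger than a power of $\log M$. This proves (a), with an exponent independent of $q$.

Since $\|T\|+\|\tilde T\|\le C/|d|$ and $d$ has bounded density, (9) gives (b).

If a null vector $u$ is supported in the site, then $\mathcal P^{\mathsf T}(X+zf\otimes f)u=0$. As $\mathcal P^{\mathsf T}$ is injective on the range of $F$, this forces $u=0$. So the contents are admissible.

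**Step 4: the emitted wave.** We have $\mathcal G^{-i}f=(1+o(1))\varepsilon\,\mathcal GF\beta$, and
$$cs_1\le\|\chi\mathcal GF\beta\|\le\|\chi\mathcal G|F\beta|\|\le Cs_1.$$
This gives the bound on $\gamma$. By Lemma 4, both $\mathcal GF\beta/s_1$ and $\mathcal G|F\beta|/s_1$ converge along subsequences in $\Omega_{\rm out}$. The second limit is nonnegative, so its only singular term is $K_2(r)\sin2\theta$. The first is dominated by the second, and is therefore a nonzero multiple of $\partial_1\partial_2\mathcal G_\infty(0,\cdot)$.

Finally, monotone convergence of the forms gives $\mathcal G\chi\to\mathcal G_\infty\chi$. In particular $s_1\to0$, so the finite-rank perturbation does not change this limit. ∎

### 3.4. Generations

Let $M_k=2^{2^k}$ and $t_k=M_k^{-C_0-1}$, for large $k$. By (a), we can sample the true potential as follows. Each site is, independently, a *resonator of generation $k$* with probability $t_k$, and is then sampled as in Proposition 1 with $M=M_k$. The other sites follow the residual law, which dominates the product law on configurations bounded by $2$.

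A resonator is *open* if its content is $V_*+X-if\otimes f$, and *closed* if $-i$ is replaced by $\mathsf c$. In the *state* $\mathcal S_k$, all resonators of generation at least $k$ are open, and all other cells carry their true potentials.

**Lemma 6.** *Suppose $M_k^q\ge N^{1000}$. In a regular operator on $\mathbb T_N$, replace closed resonators of generations at least $k$ by their true potentials. Outside an event of probability $N^{-100}$, each block $S_{aa'}$ changes by at most $N^{-100}$ in norm.*

*Proof.* Let $u=GY_ae$ and $u'=G'Y_{a'}e'$ be waves of the two operators. In a modified block, a cutoff gives $\vartheta u=\mathcal G^{\mathsf c}h$ and $\vartheta u'=\mathcal G^\omega h'$. Here $h$ is supported on the free cells, with $\|h\|\le C(1+\max\omega_n)(1+\|u\|_Q)$, and likewise for $h'$.

By the resolvent identity, the change of the matrix element is $2i$ times the sum, over modified blocks, of the bilinear pairings $\langle h',(\mathcal G^\omega-\mathcal G^{\mathsf c})h\rangle$. Use (b), (3) and (8). ∎

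## 4. Screening

In this section $M=M_k$ is large, $N\ge M$, and $\log N\le\log^2M$. We start from $\mathcal S_k$ on $\mathbb T_N$ and make each free cell absorbing independently with probability $p$. For $p=1$ all waves decay exponentially. We will decrease $p$ to $0$.

For a wave $\psi=Gf$, let $r_Q=\langle f_Q,\psi\rangle$ if the block $Q$ contains an open resonator with vector $f_Q$, and $r_Q=0$ otherwise. We fix $s=\frac14$.

### 4.1. A resonator detects every wave

**Lemma 7.** *Given $\Lambda,\theta>0$, there is $c>0$ such that the following holds for large $k$. Let $B_1=B_1(Q)$ be erased in an admissible operator with resolvent $G^1$. Let $f$ vanish on $B_2=B_2(Q)$, put $\psi^1=G^1f$, and assume*
$$\|\psi^1\|_{B_2}\le\Lambda,\qquad\|\chi_{B_2}G^1\chi_{B_2}\|\le\Lambda,\qquad\|\psi^1\|_{B_1}\ge\theta.$$
*Put any open resonator of generation $k$ in a block $Q'\subset B_1$. Give the other cells of $B_1$ independent uniform potentials in $[1,2]$, except that one cell outside $Q'$ may stay absorbing. Then $\mathbb E|r_{Q'}|^s\ge c\gamma^s$.*

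*Proof.* Suppose that $\mathbb E|r_{Q'}/\gamma|^s\to0$ along a sequence with $k\to\infty$. Denote by $\psi^z$ and $r(z)$ the wave and its response when the varied cells have complex potentials $z$.

When all these cells are absorbing, the incoming wave is bounded on them, by Lemma 2. The wave emitted by the resonator has norm $O(\gamma)$ on them, as one sees by cutting off $\mathcal G^{-i}f_{Q'}$. So Lemma 1(iii) gives $r(z)/\gamma\to0$ for every $z$ with negative imaginary parts.

Use the coordinates of Section 3 in $Q'$. Keep all varied cells absorbing except six. Put $z_1$ on $(-2,-1)\times(-1,0)$, put $z_2$ on $(-3,-2)\times(-1,0)$, and put $z_3$ on the four cells above and below these two. We take $\operatorname{Re}z_i>E+1$.

Repeat the proof of Lemma 2 with a cutoff which also vanishes on the six cells. Together with the hypotheses and Caccioppoli's inequality, it gives two facts, uniformly in $z$. The wave $\psi^z$ is bounded in $H^1$ near $B_1$, and its norm on the absorbing free cells of $B_1$ is at least $c\theta$. So all the limits below exist along subsequences, in $L^2(B_1)$, and are nonzero.

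First let $k\to\infty$, with limit $u^z$. On $Q'$ write $\vartheta\psi^z=\mathcal G^{-i}h$, with $h$ supported on the free cells. Then $r(z)$ is the pairing of $h$ with $\mathcal G^{-i}f_{Q'}$. Proposition 1(c) gives $\partial_1\partial_2u^z(0)=0$.

Next let $z_3\to\infty$, and let $z_1,z_2$ become real. The limit satisfies Dirichlet conditions on the long sides and the right end of the guide $(-3,0)\times(-1,0)$. Let $y_j$ solve
$$y''=(\pi^2j^2+V-E)y,\qquad y(0)=0,\quad y'(0)=1,$$
along the guide, where $V=v_0$ on the mouth. Let $d_j(z)$ be the $j$-th sine coefficient of $\partial_1u^z$ on the edge $x_1=-3$. Separation of variables gives
$$\sum_jj\,d_j(z)/y_j'(-3)=0.$$

Finally let $z_2\to\infty$. The wave tends to zero in the guide. Changing $z_1$ changes the wave on the absorbing cells by at most a constant times its norm on the cell of $z_1$. So the limit $u$ outside the guide does not depend on $z_1$, and it vanishes on the edge. Let $d_j=O(j)$ be the sine coefficients of its normal derivative there. Since $\sqrt{z_2}\,e^{\sqrt{z_2}}/y_j'(-3)\to-2/y_j(-2;z_1)$, dominated convergence gives
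$$\sum_jj\,d_j/y_j(-2;z_1)=0.$$

By a diagonal argument this holds for a set of $z_1$ with an accumulation point. It is therefore an identity of meromorphic functions. The largest zero of $y_j(-2;\cdot)$ is strictly decreasing in $j$. The first $j$ with $d_j\ne0$ would thus produce a pole, so all $d_j$ vanish. Hence $u$ has zero Cauchy data on the edge, and $u=0$ by unique continuation. This is a contradiction. ∎

**Lemma 8.** *Let $p\le\frac12$, and allow one prescribed free cell to be forced to be absorbing. For every $\theta>0$ there is $K_\theta$ such that, for $f$ vanishing on $B_3=B_3(Q)$ and conditionally on the outside of $B_3$,*
$$\mathbb E\|\psi\|_Q^s\le K_\theta M^C\sum_{Q'\subset B_1}\mathbb E|r_{Q'}|^s+\theta\sum_{Q'\subset B_3}\mathbb E\|\psi\|_{Q'}^s.$$

*Proof.* Let $\psi^1$ and $G^1$ be obtained by erasing $B_1$, and put $\alpha=\alpha_{B_3}$. By (5), (6) and Lemma 3:

- $\mathbb E\|\psi\|_Q^s\le C\,\mathbb E\|\psi^1\|_{B_1}^s$;
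- $\|\psi^1\|_{B_2}/\alpha$ and $\|\chi_{B_2}G^1\chi_{B_2}\|$ have bounded moments of order $\frac12$;
- $\alpha^s\le C\sum_{Q'\subset B_3}\mathbb E\|\psi\|_{Q'}^s$.

For large $\Lambda$, the event that one of the two quantities in the second line exceeds $\Lambda$ contributes at most $\theta'\alpha^s$ to $\mathbb E\|\psi^1\|_{B_1}^s$, with $\theta'$ arbitrarily small. So does the event $\|\psi^1\|_{B_1}^s<\theta'\alpha^s$.

On the remaining event, apply Lemma 7 to $\psi^1/\alpha$, with $Q'$ not containing the forced cell. Conditionally on the outside of $B_1$, the law inside $B_1$ dominates $ct_k$ times the law used there. Moreover $\gamma\ge M^{-C_0}$. ∎

### 4.2. Mean fluxes

Second moments are dominated by resonances, so Lemma 8 does not give them directly. We will apply it near a local maximum of the wave.

Fix a port $a$ and condition on the content of its block. If $a$ is a resonator, let $f=Y_a$. If $a$ is a cell, let $f$ be a standard Gaussian vector in a finite-dimensional subspace of its port space. All bounds will be uniform in that subspace, so mean squares yield Hilbert–Schmidt norms.

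For a free cell $x$, let $\Phi_x$ be the flux of $Gf$ into $x$ when $x$ is forced to be absorbing. By (8), $\mathbb E\Phi_x^{3/2}\le C$ for $x\ne a$. Put $R_0=\lceil\log^2N\rceil$.

**Lemma 9.** *Let $p\le\frac12$ and fix $K$. Let $x$ be more than $10R_0$ blocks away from $a$, and let $U$ be the union of the blocks within $3R_0$ steps of $x$. Then*
$$\mathbb E\Phi_x\le R_0^{-3}\sum_{x'\subset U}\mathbb E\Phi_{x'}+M^C\sum_{Q\subset U}\mathbb E|r_Q|^2+N^{-K}.$$

*Proof.* **Step 1.** Put $\mathcal U=\sum_{x'\subset U}\mathbb E\Phi_{x'}$. We claim that for any regular modification of the operator inside $U$, the mean flux into the free cells of $U$ is at most $R_0^C\mathcal U$.

Let $\Gamma_U$ equal $R_0^{-2}$ on the non-absorbing free cells of $U$. By (5), Lemma 1(ii) and (6), the mean flux is at most $R_0^C\,\mathbb E\alpha_U^2$.

It remains to bound $\alpha_U$. Let $\psi^\flat=(A-i\Gamma_U)^{-1}f$ for the unmodified operator. With conditional probability at least $\frac12$, the free potentials in $U$ are at most $R_0$, and then $\alpha_U\le CR_0\|\psi^\flat\|_U$. Choose a cell $x'$ on which $\psi^\flat$ has norm at least $cR_0^{-1}\|\psi^\flat\|_U$, and make it absorbing. By the resolvent identity, the new wave has norm at least $R_0^{-C}\|\psi^\flat\|_U$ on $x'$, and at most $R_0^C\|\psi^\flat\|_U$ on $U$. Lemma 1(iii), applied to its pairing with a unit vector on $x'$, gives
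$$\int_0^1\Phi_{x'}(\omega+\tau\Gamma_U)\,d\tau\ge R_0^{-C}\|\psi^\flat\|_U^2.$$
By (5), $\mathbb E\alpha_U^2\le R_0^C\mathcal U$. This proves the claim.

**Step 2.** From now on $x$ is absorbing, and distances are counted in blocks. Choose a block $y$ maximizing $e^{-|y-x|}\|\psi\|_y$. By (3) and (8), for large $K'$ the event $\max_y\|\psi\|_y>N^{K'}$ contributes $O(N^{-K-1})$ to $\mathbb E\Phi_x$. So does the event $\Phi_x<N^{-K-1}$. Otherwise $|y-x|\le R_0$, and the following event $\mathcal G_y$ holds:
$$\|\psi\|_{y'}\le e^{|y'-y|}\|\psi\|_y\ \text{ for all }y',\qquad\Phi_x^{1/2}\le e^{-|x-y|}\|\psi\|_y,\qquad\|\psi\|_y\le N^{K'}.$$

Fix $y$. Let $j$ be an even integer close to $C_1\log R_0$, with $C_1$ to be chosen, and put $\delta=e^{-4j}$ and $B=B_j(y)$. Let $\bar\Gamma=\chi_{B_1(y)}+\delta\chi_B$, and let $\Gamma$ be its restriction to non-absorbing cells. With $\psi'$ and $\psi_\tau$ as in Lemma 3, put
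$$\beta^2=\|\bar\Gamma^{1/2}\psi'\|^2+\|\mathbf 1_x\psi'\|^2.$$
By Step 1, $\mathbb E\beta^2\le R_0^C\mathcal U$, with an exponent independent of $C_1$.

We have $\psi_\tau-\psi'=-(\tau+i)G_\tau\Gamma\psi'$, where $G_\tau=(A+\tau\Gamma)^{-1}$. The identity for $\operatorname{Im}G_\tau$ gives, for $|\tau|\le1$,
$$\|\mathbf 1_x(\psi_\tau-\psi')\|^2\le|\tau+i|^2\operatorname{Im}\langle\Gamma\psi',G_\tau\Gamma\psi'\rangle\le2|\langle\Gamma\psi',\psi_\tau\rangle|.$$
In the last step we dropped the term $-\|\Gamma^{1/2}\psi'\|^2$. Also,
$$\|\mathbf 1_x\psi_\tau\|^2\le4\|\mathbf 1_x(\psi_\tau-\psi')\|^2+2\|\mathbf 1_x\psi_\tau\|\|\mathbf 1_x\psi'\|.$$
If $\psi_\tau$ satisfies $\mathcal G_y$, these two inequalities imply
$$\|\mathbf 1_x\psi_\tau\|^2\le C\|\psi_\tau\|_y\big(\|\psi'\|_{B_{j/2}(y)}+e^{-j/2}\beta\big).$$
By (7) with exponent $1-1/\log N$, the integral of $\|\psi_\tau\|_y$ over these $\tau$ is at most $C\beta\log N+N^{-K-2}$. Hence (5) gives
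$$\mathbb E[\Phi_x;\mathcal G_y]\le C\log N\,\big(e^{-j/2}\,\mathbb E\beta^2+e^{j/2}\,\mathbb E\|\psi'\|_{B_{j/2}(y)}^2\big)+N^{-K-1}.\tag{10}$$

**Step 3.** Condition on $f$ and on the outside of $B$. Put $m(Q)=\mathbb E\|\psi\|_Q^s$, and $\mathfrak m=\delta^{-C}\alpha_B$ with a large fixed exponent. By (5), (6) and (7), $m(Q)\le\mathfrak m^s$ whenever $B_1(Q)\subset B$. By (6), $\mathbb E\|\psi'\|_B^4\le\mathfrak m^4$.

Iterate Lemma 8 $\lfloor j/10\rfloor$ times. For $Q\subset B_{j/2}(y)$ and $\theta<1/98$ this gives
$$m(Q)\le2K_\theta M^C\sum_{Q'\subset B}\mathbb E|r_{Q'}|^s+(49\theta)^{\lfloor j/10\rfloor}\mathfrak m^s.$$
Lemma 1(iii) and (5) bound $\mathbb E\|\psi'\|_Q^s$ by $C\kappa^s\mathfrak m^s+C\kappa^{-C}m(Q)$. Interpolating with the fourth moment, we get, for all $0<\kappa<1$,
$$\mathbb E\|\psi'\|_Q^2\le\kappa\,\mathfrak m^2+C\kappa^{-C}m(Q)^{2/s}.$$

Take $\kappa=e^{-C'j}$ with $C'$ large, and then a small constant $\theta$. By (6), $\mathbb E\alpha_B^2\le\delta^{-C}\mathbb E\beta^2$. Removing the conditioning, we obtain
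$$\mathbb E\|\psi'\|_{B_{j/2}(y)}^2\le e^{-j}\,\mathbb E\beta^2+e^{Cj}M^C\sum_{Q\subset B}\mathbb E|r_Q^x|^2.\tag{11}$$
The superscript recalls that $x$ is forced to be absorbing.

**Step 4.** Apply Lemma 1(iii) to $r_Q$ as a function of the potential in the cell $x$. Here $\mathfrak m\le|r_Q^x|+\Phi_x^{1/2}$, so for small $\kappa$,
$$\mathbb E|r_Q^x|^2\le\kappa\,\mathbb E\Phi_x+C\kappa^{-C}\,\mathbb E|r_Q|^2.$$
Insert this and (11) into (10), and sum over $y$. Choose $C_1$ large, and then $\kappa=M^{-C}$ with a large exponent. Powers of $R_0$ and of $e^j$ are $M^{o(1)}$, and the lemma follows. ∎

### 4.3. Moments and locality

Assign to each port the position of its cell or site, and put
$$\mathcal D_n(p)=\mathbb E\sum_{a,a'}|a-a'|^{2n}\|S_{aa'}\|_{HS}^2.$$

**Proposition 2.** *For every $n\ge1$ there is $C_n$, independent of $q$, such that $\mathcal D_n(p)\le M^{C_n}N^2$ for all $p\in[0,1]$ and large $k$.*

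*Proof.* Let $p=1$. The flux absorbed beyond a ring of blocks equals the current through that ring. By Caccioppoli's inequality, this is at most a constant times the flux absorbed in the ring. So the flux decays exponentially and, with (8), $\mathcal D_n(1)\le CN^2$.

Let $\mathcal A$ be the part of $\mathcal D=\mathcal D_n$ in which $a'$ is an absorbing cell. Multiply Lemma 9 by $|x-a|^{2n}$ and sum over $x$. Its first term is absorbed on the left, and (8) handles the cells near $a$. For $p\le\frac12$ this gives
$$\mathcal A\le pM^C(\mathcal D+N^2).\tag{12}$$

By Russo's formula, $-p\mathcal D'(p)$ is the expected sum, over absorbing cells $x$, of the change caused by closing $x$ with the value $\omega_x$. By (2), the phase $\zeta$ of $\omega_x$ has a Lipschitz density on the circle. Its Fourier coefficients are summable, so $\bar K_x=\mathbb E\,\zeta(1-S_{xx}\zeta)^{-1}$ is uniformly bounded.

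Expand the squares using (4). The quadratic terms contribute at most $C\mathcal A$, by Lemma 1(ii) and $|a-a'|^{2n}\le4^n(|a-x|^{2n}+|x-a'|^{2n})$. Let $\Pi$ be the projection on the absorbing cells, and $\bar K=\bigoplus\bar K_x$. Up to another $C\mathcal A$, the cross terms add up to twice the real part of the weighted inner product of $S$ with $S\Pi\bar K\Pi S$.

We estimate this product as one estimates a paraproduct. For dyadic $r$, write $S=S^<+S^>$. Here $S^<$ is obtained by multiplying the entries by a smooth function of $a-a'$, equal to $1$ for $|a-a'|\le r/2$ and to $0$ for $|a-a'|\ge r$. Its Fourier coefficients have bounded sum, so $\|S^<\|\le C$. On entries at distance greater than $2r$,
$$S\Pi\bar K\Pi S=S^>\Pi\bar K\Pi S+S^<\Pi\bar K\Pi S^>.$$
These entries therefore have Hilbert–Schmidt norm at most $C\|S^>\Pi\|_{HS}$. Multiplying the square by $r^{2n}$ and summing over $r$, we conclude that
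$$-p\mathcal D'(p)\le C\sqrt{\mathcal D\mathcal A}.$$
This constant depends only on $n$ and $\rho$.

Since also $\mathcal A\le\mathcal D$, (12) shows that $\log(\mathcal D+N^2)$ exceeds its value at $p=1$ by at most
$$C\int_0^1\min\big(1,\sqrt{pM^C}\big)\frac{dp}p\le C\log M.\qquad∎$$

**Lemma 10.** *For every $K$ there is $B$, independent of $q$, with the following property for large $k$ and $M^B\le R\le M^{20B}$. Let $A,A'$ be regular operators, possibly on different tori. Suppose that they coincide on the support of a cutoff $\vartheta$, of diameter at most $R^{20}$, with $\vartheta=1$ at a port $a$. Suppose that within distance $R$ of $\operatorname{supp}\nabla\vartheta$, the operator $A$ is in the state $\mathcal S_k$ and the port $a$ is absent. Then, outside an event of probability $R^{-K}$,*
$$\|S'_{\cdot a}-\vartheta S_{\cdot a}\|_{HS}\le R^{-K}.$$

*Proof.* Take a torus of side comparable to $R$, with $p=N^{-2}$. Two given free cells $x,y$ are the only absorbing cells with probability at least $cN^{-4}$. In that configuration, Proposition 2 gives
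$$\mathbb E\|\mathbf 1_xG^{xy}\mathbf 1_y\|^2\le CM^{C_n}N^6|x-y|^{-2n}.$$
Restore $\omega_y$ and then $\omega_x$ by the resolvent identity. This multiplies the norm by two factors of the form $1+|\omega+i|\,\|\mathbf 1G\mathbf 1\|$, which are controlled by (8).

Given $K'$, take $n$ and then $B$ large. We find that in the state $\mathcal S_k$, outside an event of probability $R^{-K'}$, $\|\mathbf 1_xG\mathbf 1_y\|\le R^{-K'}$ for all free cells at distance at least $R/4$.

Let $\psi=GY_a$. Around each block meeting $\operatorname{supp}\nabla\vartheta$, cut $\psi$ off and apply the resolvent of such a torus, filled with the same data. With (3) and (8), this shows that $h=[-\Delta,\vartheta]\psi$ is smaller than any prescribed power of $R^{-1}$, outside an event of equally small probability, once $K'$ is large. Finally $G'Y_a=\vartheta\psi-G'h$, and (3) and (8) bound $Y^{\mathsf T}G'h$. ∎

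## 5. Vanishing of the conductivity

We now fix the parameters. Take $K=10^4$ and an integer $B\ge C_2$ for which Lemma 10 holds. Put $R_k=M_k^B$ and $N_k=\ell R_k^{10}$. Choose $m$ with $2^m\ge12B$, and then $q=20KB2^m$. This order is legitimate because $B$ does not depend on $q$. Lemma 6 then applies to generation $k$ on all tori of side at most $N_{k+m}$.

### 5.1. Closing one port

Here all ports are one-dimensional. For a function $g$ on the ports with values in a real Hilbert space, put $W_{ab}=|S_{ab}|^2$ and
$$\mathcal E(g)=\tfrac12\sum_{a,b}W_{ab}|g_a-g_b|^2,\qquad D_x(g)=\sum_aW_{xa}(g_a-g_x),\qquad e_x(g)=\sum_aW_{xa}|g_a-g_x|^2.$$
Let $w_x=1-W_{xx}$. A port with $w_x=0$ can be closed without any effect.

For $w=w_x>0$, put $u_a=S_{ax}/\sqrt w$ and $\xi=-\bar S_{xx}$, and write $S_{ab}=S^0_{ab}+\xi u_au_b$ for $a,b\ne x$. Unitarity gives $S^0\bar u=0$. By (4), closing $x$ replaces $\xi$ by $(\zeta+\xi)/(1+\bar\xi\zeta)$. For uniform $\zeta$, this is the exit point from the unit disc of a Brownian motion started at $\xi$.

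We may stop this motion earlier, at a point $\xi'$. The port then remains open, with $w'=1-|\xi'|^2$, the same $S^0$, and the same $u$ up to a phase. We call either operation a *move*. By the strong Markov property, the law of the final network does not depend on how the moves are scheduled.

**Lemma 11.** *For a move at $x$, put $\kappa=\mathbb E|\xi'-\xi|^2/w^2$. The change of $\mathcal E(g)$ has mean $-\kappa|D_x(g)|^2$ and variance at most $16\kappa\,e_x(g)^2$.*

*Proof.* Assume $g_x=0$. Expanding, and using $S^0\bar u=0$, we find that as a function of $\xi$,
$$\mathcal E(g)=\text{const}+\operatorname{Re}(\xi\,\Xi)-|\xi|^2|D_x/w|^2,\qquad\Xi=-2\sum_{a,b}\bar S^0_{ab}u_au_b\,g_a\cdot g_b.$$
The ratios $D_x/w$ and $e_x/w$ do not depend on $\xi$. Both $|\Xi|/2$ and $|D_x/w|^2$ are at most $e_x/w$. Since $\mathbb E\xi'=\xi$, the lemma follows. ∎

### 5.2. The conductivity tends to zero

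Let $h(x)=\frac N{2\pi}(e^{2\pi ix_1/N},e^{2\pi ix_2/N})\in\mathbb R^4$. In the state $\mathcal S_k$ on $\mathbb T_N$, define
$$\sigma_k(N)=N^{-2}\,\mathbb E\,\mathcal E(h),\qquad\sigma_k=\sigma_k(N_k).$$
By Proposition 2, pairs of ports at distance greater than $R_k$ contribute $O(R_k^{-1})$. By Lemma 10, the other terms are insensitive to the size of the torus. Thus
$$\sigma_k(N)=\sigma_k+O(R_k^{-1})\qquad(N_k\le N\le N_{k+m}).\tag{13}$$
On $\mathbb T_{N_{k+1}}$, close generation $k$ and apply Lemmas 11 and 6. This gives $\sigma_{k+1}\le\sigma_k+O(R_k^{-1})$. So $\sigma_k$ converges to a finite limit $\sigma$.

**Proposition 3.** $\sigma=0$.

*Proof.* Suppose $\sigma>0$. Consider $\mathcal S_k$ on $\mathbb T_{N_{k+m}}$, and take $L=R_k^4$ as the unit of length, for $h$ as well. In dimension two, this leaves the energy per unit area unchanged.

Let $X$ consist of the ports of generations $k,\dots,k+m-1$. The density of the other ports tends to zero. By (13) and Lemma 6, closing all of $X$ decreases the mean of $\mathcal E(h)$ per unit area by $o(1)$. By Lemma 11, the same holds for the remaining decrease from any intermediate stage.

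At any such stage, change $h$ by $D_x(h)/2$ at each open $x\in X$. This lowers $\mathcal E(h)$ by at least $\frac12\sum|D_x(h)|^2$, and does not affect the final energy. Hence
$$\mathbb E\sum_{x\in X\text{ open}}|D_x(h)|^2=o(\text{area}).\tag{14}$$

Fix a radial $\phi\in C_c^\infty(\mathbb R^2)$ with $\int|\nabla\phi|^2=2$. Put $\phi_v=\phi(\cdot-v)$, with $v$ uniform on the torus. Then $\mathcal E(\phi_v)\to\sigma$ in probability. Indeed, in the original units and up to $o(1)$ in mean, Proposition 2 and Lemma 10 express it as a sum of $O(L^2)$ terms. Each is $O(R_k^2/L^2)$, and they are independent beyond distance $CR_k$. The mean tends to $\sigma$, and the variance is $O(R_k^6/L^2)$.

**Step 1: reduction to a bounded density of ports.** Write $e_x=e_x(h)$. Given a threshold $\mu$, repeat the following move as long as some open $x\in X$ has $e_x\le\mu$.

- If $e_x/w\le2\mu$, close $x$.
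- Otherwise put $w^*=2\mu w/e_x\in[2w,1)$, and run the Brownian motion until $1-|\xi|^2$ equals $0$ or $w^*$.

In the second case the port survives with probability
$$\pi=\frac{\log(1-w)}{\log(1-w^*)}\in\Big[\frac w{w^*}(1-w^*),\ \frac w{w^*}\Big].$$
So $\kappa=(w-\pi w^*)/w^2\le w^*/w$. In both cases $\kappa e_x^2\le2\mu^2$, and the port is closed with probability at least $\frac12$.

Run this procedure for successive dyadic thresholds, from an arbitrarily small one up to a fixed $\lambda$. After threshold $\mu$, at most $2\mathcal E(h)/\mu$ ports of $X$ remain. The next threshold needs, on average, at most twice that many moves. Summing a geometric series gives
$$\mathbb E\sum_{\rm moves}\kappa\,e_x^2\le C\lambda\cdot\text{area}.$$
The surviving set $\mathcal X$ has mean density at most $C/\lambda$.

By Taylor's formula,
$$\int|D_x(\phi_v)|^2dv\le C(|D_x(h)|^2+e_x^2),\qquad\int e_x(\phi_v)^2dv\le Ce_x^2.$$
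So Lemma 11 shows that the whole procedure changes $\mathcal E(\phi_v)$ by at most $C\sqrt\lambda+o(1)$ in $L^1$. Fix $\lambda$ small enough that afterwards $\mathcal E(\phi_v)\ge\sigma/2$ with probability at least $\frac34$.

In any fixed disc around $v$, the number of points of $\mathcal X$ and the sum of their $e_x$ have bounded means. Other ports are absent with probability tending to $1$. Very short and very long pairs therefore contribute little to $\mathcal E(\phi_v)$. Thus, for some $c>0$ and with probability at least $c$,
$$\text{there are open }x,y\in\mathcal X\text{ within }1/c\text{ of }v\text{ with }|x-y|\ge c\text{ and }|S_{xy}|\ge c.\tag{15}$$

Now close each port of $\mathcal X$ independently with probability $\frac12$. If $x$ and $y$ stay open, the conditional mean of $S_{xy}$ is unchanged. So (15) persists with a smaller $c$.

Given $\mathcal X$, all subsets are equally likely to be closed. Hence, by (14), $D_x(h)\to0$ in probability near $v$, and this remains true after closing any one or two further ports near $v$. To see this, restrict to the event that the disc contains at most $n$ points of $\mathcal X$, which costs a factor $n^2$, and then let $n\to\infty$.

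**Step 2: the limit network.** Along a subsequence, the positions relative to $v$ and the entries of $S$ converge in law. The limit is a locally finite family of ports in the plane, possibly with repeated positions. The bound on the $e_x$ makes the tails of the rows uniformly small, so the limit $S$ is symmetric and unitary.

Let $g$ be either coordinate function, and put
$$U_{xy}=\sum_a\bar S_{ax}(g_a-g_x)S_{ay}.$$
The same tail bound shows that these entries pass to the limit. They form the Hermitian matrix $S^*gS-g$, and $U_{xx}=D_x(g)$.

Closing a port $z$ with $w_z>0$ gives, with $\beta=\zeta/(1-\zeta S_{zz})$,
$$S'_{xy}=S_{xy}+\beta S_{xz}S_{zy},$$
$$U'_{xy}=U_{xy}+\beta S_{zy}U_{xz}+\overline{\beta S_{zx}}\,U_{zy}+|\beta|^2\bar S_{zx}S_{zy}U_{zz}.$$
In the limit, the diagonal of $U$ vanishes, and it still vanishes after closing one or two ports with almost any phases.

Closing $y$ gives $\operatorname{Re}(\beta S_{xy}U_{xy})=0$ for almost every $\beta$ on a circle. Hence
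$$S_{xy}U_{xy}=0.\tag{16}$$
The same identity holds after closing any third port.

Suppose $U_{xy}\ne0$. Then $S_{xy}=0$, so by the definition of $U_{xy}$ there is a third port $z$ with $S_{xz}S_{zy}\ne0$. By (16), $U_{xz}=U_{zy}=0$. Closing $z$ therefore gives $U'_{xy}=U_{xy}\ne0$ and $S'_{xy}=\beta S_{xz}S_{zy}\ne0$. This contradicts (16) for the new network.

So $U=0$. The vector $((g_a-g_x)S_{ax})_a\in\ell^2$ is then orthogonal to every column of the unitary matrix $S$, and vanishes. Hence $S_{xy}=0$ whenever $x$ and $y$ have different positions. This contradicts (15). ∎

## 6. Localization properties for $H(\omega)$

### 6.1. Proof of Theorem 2

Let $L=R_k^{10}$ and $N=10\ell L$. Start from $\mathcal S_k$ on $\mathbb T_N$. Make absorbing one free cell $a$, taken as the origin, and all free cells beyond distance $L$. Put $r_j=4^j\sqrt L$ for $0\le j<n$, where $n=\lfloor\frac12\log_4L\rfloor-1$.

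First close the resonators in the annuli $2r_j<|x|<3r_j$. Let $X_j$ be the set of resonators lying between the $(j-1)$-th and the $j$-th annulus, with $X_0$ those inside the first one. We close $X_0,X_1,\dots$ in this order.

Let $A_j$ coincide with the operator obtained after closing the annuli on $r_j<|x|<4r_j$, and be erased elsewhere. In $A_j$, let $g_j$ be the sum of $|S_{xy}|^2$ over the resonators with $\frac32r_j\le|x|\le2r_j$ and $3r_j\le|y|\le\frac72r_j$. The $g_j$ are independent. They do not depend on the phases used to close the sets $X_i$.

Compare $A_j$, by Lemma 10, with the state $\mathcal S_k$ in which only the $j$-th annulus is closed. Apply Lemma 11 to a function equal to $1$ inside this annulus and $0$ outside, with Lipschitz constant $1/r_j$. This gives
$$\mathbb Eg_j\le C\sigma_k(N)+o(1).$$
By (13) and Proposition 3, this tends to zero uniformly in $j$.

Let $T_j$ be the block of $S$ from $a$ to all other open ports, just before $X_j$ is closed. By (8) and Lemma 1(ii), $\mathbb E\|T_j\|_{HS}^2\le CL^2$. Denote by $Z$ the ports beyond the $j$-th annulus. By (4),
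$$T_{j+1}=S_{Za}+S_{ZX_j}K(\zeta)S_{X_ja}.$$
Apply Lemma 10 with $R=R_k$ and with cutoffs in the open regions on both sides of the annulus. Outside an event of probability $L^{-900}$,
$$\|S_{Za}\|_{HS}\le L^{-900},\qquad\|S_{ZX_j}\|_{HS}^2\le g_j+L^{-900}.$$
Parts (i) and (ii) of Lemma 1 then show that, averaging over the phases of $X_j$,
$$\mathbb E_{X_j}\|T_{j+1}\|_{HS}^{1/2}\le\min(1,Cg_j^{1/4})\|T_j\|_{HS}^{1/2}+\eta_j,\qquad\mathbb E\eta_j\le L^{-100}.$$
Iterating, and using the Cauchy–Schwarz inequality and independence, we get for large $k$
$$\mathbb E\|T_n\|_{HS}^{1/2}\le CL\prod_{j<n}\big(C\,\mathbb Eg_j^{1/2}\big)^{1/2}+nL^{-100}\le L^{-50}.$$
The last step uses that $n$ is proportional to $\log L$ while each factor tends to zero.

Close all remaining resonators. By Lemma 1(ii), this does not increase the mean. Then restore the true potentials by Lemma 6, and restore $\omega_a$ by the resolvent identity and (8). Let $G^{\rm out}$ be the resulting resolvent, which has true potentials except on the outer absorbing cells. With $\chi_{\rm out}$ the indicator of those cells,
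$$\|\mathbf 1_aG^{\rm out}\chi_{\rm out}\|\le L^{-30}\quad\text{with probability at least }1-CL^{-10}.\tag{17}$$

Suppose that $u$ solves $(H(\omega)-E)u=0$ within distance $2L$ of $a$. Take a cutoff $\vartheta$ whose gradient lies among the outer absorbing cells. Then $\mathbf 1_au=\mathbf 1_aG^{\rm out}h$, where $h$ is supported on those cells and $\|h\|\le C(1+\max\omega_n)\|u\|$. Hence $\|\mathbf 1_au\|\le L^{-25}\|u\|$ outside an event of probability $CL^{-10}$. This conclusion involves only the true potentials. By translation invariance it holds with any cell in place of $a$.

We also have the Wegner estimate, locally uniformly in $E$:
$$\mathsf P\big(\|R_L(E)\|\ge\eta^{-1}\big)\le C\eta L^4.\tag{18}$$
Indeed, a common shift of the couplings moves the eigenvalues at unit speed, and at most $CL^2$ of them lie in a fixed compact interval. So (18) follows from (5) with $\Gamma_n=L^{-2}$.

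Apply the bound on $\|\mathbf 1_au\|$ to every cell of $\Lambda_{4L}$, with $u=R_{12L}(E)f$ and $f$ supported in $\Lambda_{12L}\setminus\Lambda_{12L-3}$. Use (18) with $\eta=L^{-10}$ and a union bound. This proves Theorem 2 at the scale $12L$. ∎

### 6.2. Proof of Theorem 1

We use the bootstrap multiscale analysis in the following form. It combines [GK01, Theorem 3.4] and [K08, Theorem 6.1]. Their deterministic hypotheses hold for nonnegative locally bounded potentials by [GK04, Theorem A.1].

**Theorem 3** (Germinet–Klein). *Consider a $\mathbb Z^2$-ergodic random Schrödinger operator with a nonnegative, locally bounded potential, independent on disjoint squares. Suppose that (18) holds on an open interval. For each $E\in\Sigma$ in this interval there is a scale $L(E)$ with the following property. If for some $L\in6\mathbb N$ with $L>L(E)$ the event of Theorem 2 has probability greater than $1-841^{-2}$, then the operator has (EL), (SDL) and (SSEHSKD) in a neighborhood of $E$.*

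By (18) and Theorem 2, this applies at every $E>0$. Covering compact intervals by finitely many such neighborhoods gives the three properties in $(0,\infty)$. The remaining point $0$ of $\Sigma$ cannot support continuous spectrum. ∎
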